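# The limit shape of random multitriangulations via tableaux and jeu de taquin

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $k$-triangulation of a convex $n$-gon is a maximal set of chords no $k+1$ of which cross pairwise. It decomposes into $n-2k$ star polygons. We determine the limit shape of a uniformly random $k$-triangulation when $k/n$ tends to a constant in $(0,\frac12)$. With probability tending to $1$, every star follows a curve from an explicit two-parameter family, and we find the limit distribution of the parameters. We also obtain the local limit and the density of chords. The curves are deformations of the sine curves of random sorting networks.

## 1. Introduction

Correspondences of Robinson–Schensted type convert a bound on the crossings of a chord diagram into a bound on the shapes of a tableau. This is the basis of the work of Chen, Deng, Du, Stanley and Yan [5], and of Krattenthaler's bijections by growth diagrams and jeu de taquin [14, 15]. These correspondences count diagrams without $k+1$ pairwise crossing chords. They do not readily show what such a diagram looks like, since recovering one chord may require sliding through the whole tableau.

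The maximal diagrams without $k+1$ pairwise crossing chords are the *$k$-triangulations*. Pilaud and Santos [18] showed that they are built from *$k$-stars*, as triangulations are built from triangles. By [17, 20, 21] they are also arrangements of pseudolines, one for each star, and they are the reduced pipe dreams of the permutation $1^k\times w_0$. We answer the following question for $k$ proportional to $n$.

**Problem.** *Where are the chords of a typical $k$-triangulation of the $n$-gon, and what is the shape of its stars?*

The closest earlier work concerns uniformly random reduced words of the longest permutation $w_0$, or *random sorting networks*. Angel, Holroyd, Romik and Virág [3] found their density of swaps and conjectured that all trajectories approach sine curves. Dauvergne [6] proved the conjecture, building on [2, 7, 12]. That model arises from ours when $k\to\infty$ with $n-2k$ fixed. Limit shapes are also known for pipe dreams with independent tiles [8, 16]. For uniformly random *reduced* pipe dreams, see the computational study [1]. I know of no earlier limit shape theorem for multitriangulations with $k$ proportional to $n$.

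Theorem 3 in Section 3 gives the local limit. In particular, a chord joining vertices $d$ steps apart, $k<d<n-k$, is present with asymptotic probability
$$\frac2\pi\Big(\arcsin\sqrt x-\sqrt{x(1-x)}\Big),\qquad x=\frac{k(n-k)}{d(n-d)}.$$
Theorem 4, the main result, gives the limit curves of all stars. They are not sine curves, and the curve of a given amplitude does not depend on $k/n$.

Three ideas are taken from [6]: to compare the local flux of trajectories with their total number of crossings, to find the local speeds by inverting an integral transform, and to control exceptional trajectories by typical ones. For sorting networks, the local limits at different heights differ only by a change of time scale, so there is a single unknown speed distribution. Here there is a one-parameter family of them. We determine it through an inequality, obtained by ranking the trajectories by amplitude, which is forced to be an equality for all values of $k/n$ at once. Section 4 discusses consequences and the cases left open.

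## 2. Definitions and notation

Label the vertices of the polygon by the integers modulo $n$, and put $m=n-2k$. Chords joining vertices at most $k$ steps apart belong to every $k$-triangulation. A *$k$-star* consists of vertices $v_0,\dots,v_{2k}$ in cyclic order together with the chords $v_rv_{r+k}$, indices taken modulo $2k+1$.

A *cell* is a pair $(i,j)\in\mathbb Z^2$ with $k<j-i<n-k$. Its *time* is $i+j$ and its *level* is $j-i-k\in\{1,\dots,m-1\}$. Given a set $T$ of chords, we mark the cell as a *contact* if the chord $ij$ lies in $T$, and as a *swap* otherwise.

Place $m$ *wires* in the positions $1,\dots,m$. At time $\tau\in\mathbb Z$, each swap of time $\tau$ and level $a$ exchanges the wires in positions $a$ and $a+1$. A wire that is in position $y$ just before time $\tau$ *meets* the chord $ij$ with $i+j=\tau$ and $j-i-k\in\{y-1,y\}$.

**Theorem 1** (Pilaud–Pocchiola [17], Stump [21]; see also [18, 20]). *Let $T$ contain all chords joining vertices at most $k$ steps apart. Then $T$ is a $k$-triangulation if and only if the levels of its swaps with $0\le i<j<n$, read in lexicographic order of $(i,j)$, form a reduced word of $w_0\in S_m$. In this case any two wires cross exactly once in any $n$ consecutive time steps. The chords of $T$ met by a wire form a $k$-star, and this is a bijection between the wires and the $k$-stars of $T$.*

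If a wire is in position $y(\tau)$ just after time $\tau$, we call $(\tau,y(\tau))$ its *site*. Its *trajectory* is the piecewise linear function $\gamma$ with
$$\gamma(\tau/n)=\frac1n\Big(y(\tau)-\frac{m+1}2\Big).$$
Trajectories belong to the space $\mathcal C$ of $1$-Lipschitz functions with $\gamma(t+1)=-\gamma(t)$, which is compact in the uniform norm. The *amplitude* of $\gamma$ is $\max|\gamma|$. If the chord $ij$ is represented by the point $\big(\frac{i+j}n,\frac{j-i}n-\frac12\big)$, then the chords of a star lie within $O(1/n)$ of the graph of its trajectory.

Next we recall the tableau bijection. Let $\delta=(m-1,\dots,2,1)$, and write $(p,a)$ for the square in row $p$ and column $a$. The *corners* of $\delta$ are the squares $(m-a,a)$. Let $Q$ be a semistandard tableau of shape $\delta$ with entries at most $N$.

For $r=N,N-1,\dots,1$, proceed as follows. The entries $r$ are now the largest, so they lie in corners. Let $F_r$ be the set of their columns. Remove these entries from right to left. After each removal, repeatedly fill the hole with the larger of its upper and left neighbours, taking the upper one in a tie, until no such neighbour is left.

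**Theorem 2** (Edelman–Greene [9]). *The map $Q\mapsto(F_1,\dots,F_N)$ is a bijection onto the sequences of sets which, written increasingly and concatenated, form a reduced word of $w_0\in S_m$. The number of entries at most $r$ in the first row of $Q$ is the length of the longest strictly increasing subsequence of $F_1\cdots F_r$.*

For standard tableaux this is the bijection of [9], which inverts the recording map of Coxeter–Knuth insertion. The form above follows by standardisation, because descents of the tableau correspond to descents of the word.

Finally we define the limit curves. For $|z|<A<\frac12$, put
$$v(z,A)=\frac{\pi}{2(\theta+\cot\theta)},\qquad\text{where }\cos^2\theta=\frac{1-4A^2}{1-4z^2},\quad 0<\theta<\frac\pi2 .$$
This is strictly increasing in $A$ and less than $1$. We set $v(\pm A,A)=0$. Differentiation shows that
$$\Phi_A(z):=\int_0^z\frac{dz'}{v(z',A)}=\frac{2z\theta}{\pi}+\frac1\pi\arctan\frac{z\sqrt{1-4A^2}}{\sqrt{A^2-z^2}},\qquad \Phi_A(\pm A)=\pm\frac12. \tag{2.1}$$
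Let $g_A\in\mathcal C$ be the function that equals $\Phi_A^{-1}$ on $[-\frac12,\frac12]$, and let $g_0=0$. The function $g_A$ is continuously differentiable and has amplitude $A$.

## 3. The main theorems

Throughout, $T$ is a uniformly random $k$-triangulation, $n\to\infty$, and $k/n\to\kappa\in(0,\frac12)$. Put
$$M=\frac12-\kappa,\qquad x(z)=\frac{1-4M^2}{1-4z^2}\quad(|z|\le M).$$

**Theorem 3.** *There are probability measures $\mathbf P_x$, $0<x<1$, on markings of $\mathbb Z^2$ by swaps and contacts, which do not depend on $\kappa$ and have the following property. If $(j_n-i_n)/n\to\frac12+z$ with $|z|<M$, then the marking of $T$, seen from the cell $(i_n,j_n)$, converges in distribution to $\mathbf P_{x(z)}$.*

*The measure $\mathbf P_x$ depends continuously on $x$. It is invariant and ergodic under translations, and invariant under $(i,j)\mapsto(-j,-i)$. A given cell is a swap with probability*
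$$c(x)=1-\frac2\pi\Big(\arcsin\sqrt x-\sqrt{x(1-x)}\Big).$$

*Proof.* **Step 1. Tableaux and paths.** This step is the bijection of Serrano and Stump [20]. Let $N=m+k-1$, and let $F_r$ be the set of levels of the swaps $(r-1,j)$ with $j<n$. By Theorems 1 and 2, $k$-triangulations correspond to those tableaux $Q$ for which $a\in F_r$ implies $r\le k+m-a$.

Define the *depth* of an entry $r$ in row $p$ to be $k+p-r$. The condition says that every entry has nonnegative depth when it is removed. Sliding never decreases the depth of an entry, and it never moves an entry out of a corner. Depths weakly decrease along rows and columns. Hence the condition holds if and only if all depths in $Q$ are nonnegative.

The depths of $Q$ thus form a uniformly random plane partition of shape $\delta$ with entries in $\{0,\dots,k\}$. Moreover, for cells with $i\ge0$ and for $e\ge0$,
$$\begin{gathered}\text{the cell of level $a$ with $j=n-1-e$ is a swap}\\ \iff\text{an entry is removed from column $a$ at depth $e$.}\end{gathered}\tag{3.1}$$

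The squares of depth at least $e$ form a partition whose boundary is a Dyck path of length $2m$. Raise this path by $2e-1$ and call it $Y_e$. Then $Y_1<\dots<Y_k$ is a uniformly random family of positive paths with steps $\pm1$, starting and ending at the heights $1,3,\dots,2k-1$. By construction,
$$\text{the square $(p,a)$ has depth at least $e$}\iff Y_e(m-p+a)\le m-p-a+2e-1. \tag{3.2}$$

For example, let $n=8$ and $k=2$, and let the long chords of $T$ be $03,04,16,25,26,47$. Then $(F_1,\dots,F_5)=(\{3\},\{1,2\},\{3\},\{1,2\},\emptyset)$. The tableau and its depths are
$$\begin{matrix}1&2&3\\2&4\\4\end{matrix}\qquad\text{and}\qquad\begin{matrix}2&1&0\\2&0\\1\end{matrix}$$
and the two paths have the steps $UDUUDUDD$ and $UUDUUDDD$.

**Step 2. The correlation kernel.** Steps 2 and 3 adapt the method of Johansson [13] and Gorin [11] for the hexagon to paths with a wall; see also [19]. For $0\le u\le 2m$ put
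$$\ell_u=u+2k-1,\qquad b_u(y)=2^{-\ell_u}\binom{\ell_u}{(\ell_u+y)/2}.$$
At time $u$ the paths lie in $\mathcal Y_u=\{y\equiv u+1 \pmod 2: 0<y\le\min(\ell_u,\ell_{2m-u})\}$. Let $f^u_1,f^u_3,\dots$ be the orthonormal basis of functions on $\mathcal Y_u$ obtained by Gram–Schmidt from $y^d\sqrt{b_ub_{2m-u}}$, $d=1,3,\dots,2|\mathcal Y_u|-1$.

Put $D_u=\sqrt{b_{2m-u}/b_u}$. Let $B_u$ be the $\mathcal Y_{u+1}\times\mathcal Y_u$ matrix whose only nonzero entries are $B_u(y\pm1,y)=D_{u+1}(y\pm1)/(2D_u(y))$. Explicitly,
$$B_u(y\pm1,y)^2=\frac{(\ell_{u+1}+1\pm y)(\ell_{2m-u}\mp y)}{4\,\ell_{u+1}\,\ell_{2m-u}}. \tag{3.3}$$
For an odd polynomial $P$ of degree $d$ we have
$$\frac{(b_uP)(y-1)+(b_uP)(y+1)}2=b_{u+1}(y)\,\frac{(\ell_{u+1}+y)P(y-1)+(\ell_{u+1}-y)P(y+1)}{2\ell_{u+1}}.$$
The last fraction is an odd polynomial of degree at most $d$. Its coefficient of $y^d$ is that of $P$ multiplied by $1-d/\ell_{u+1}$.

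Since $P(0)=0$, it follows that $B_u$ respects the filtration by degree. So does its transpose $B_u^*$, with the factor $1-d/\ell_{2m-u}$. Therefore
$$B_uf^u_d=\sqrt{\lambda^u_d}\,f^{u+1}_d,\qquad B_u^*B_uf_d^u=\lambda^u_df_d^u,\qquad \lambda^u_d=\Big(1-\frac d{\ell_{u+1}}\Big)\Big(1-\frac d{\ell_{2m-u}}\Big).$$
If $f_d^{u+1}$ does not exist, then $\lambda_d^u=0$ and $B_uf^u_d=0$. The eigenvalues strictly decrease with $d$. Hence the orthogonal projection $\Pi_u$ onto the span of $f^u_1,\dots,f^u_{2k-1}$ is the spectral projection of $B_u^*B_u$ for the interval $[\lambda^u,1]$, where
$$\lambda^u=\lambda^u_{2k-1}=\frac{(u+1)(2m-u)}{(u+2k)(2m-u+2k-1)}. \tag{3.4}$$

The probability of a family of paths is proportional to $\prod_u\det\big(B_u(Y_e(u+1),Y_{e'}(u))\big)_{e,e'}$. By the Eynard–Mehta theorem [10], the points $(u,Y_e(u))$ form a determinantal process. The blocks of its kernel are
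$$K(u,u')=\begin{cases}\Pi_u,&u=u',\\ B_{u-1}\cdots B_{u'}(\Pi_{u'}-I),&u>u',\\ (B_u^*B_u)^{-1}\Pi_uB_u^*\,K(u+1,u'),&u<u',\end{cases}$$
where the inverse is taken on the range of $\Pi_u$.

**Step 3. The limit near the wall.** Let $a_n=j_n-i_n-k$, let $x=x(z)$, and keep $u-2a_n$ fixed. By (3.4), $\lambda^u\to1-x$. The $B_u$ have norm at most $1$. By (3.3), they and their transposes converge strongly, on the appropriate parity classes, to the operator
$$f(y)\mapsto\tfrac12\big(f(y-1)+f(y+1)\big),\qquad f(0)=0.$$
The sine transform turns this operator into multiplication by $\cos\omega$, $0<\omega<\frac\pi2$. Its square has no eigenvalues. Hence the spectral projections $\Pi_u$ converge strongly, and so do the uniformly bounded operators $(B_u^*B_u)^{-1}\Pi_u$.

Put $\omega_x=\arcsin\sqrt x$. Seen from time $2a_n$, the point process therefore converges to the determinantal process with kernel
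$$K_x(u,y;u',y')=\frac4\pi\int_0^{\pi/2}\big(\mathbf 1_{\omega<\omega_x}-\mathbf 1_{u>u'}\big)(\cos\omega)^{u-u'}\sin(\omega y)\sin(\omega y')\,d\omega .$$

We need two properties of this limit.

- It is stationary and mixing under $u\mapsto u+2$. Indeed, dividing $K_x$ by $(\cos\omega_x)^{u-u'}$ does not change the process, and the new kernel tends to $0$ as $|u-u'|\to\infty$.
- At an even time, the heights $1,3,\dots,2E+1$ are all occupied with positive probability, for every $E$. This probability is the Gram determinant of linearly independent functions on $(0,\omega_x)$.

**Step 4. Back to the polygon.** Consider a fixed finite set of cells around $(i_n,j_n)$, all with $|j-j_n|\le L$. The law of $T$ is invariant under rotation, so we may assume $j_n=n-1-L$. For large $n$ these cells have $i\ge0$. By (3.1), we need to know the removals at depth at most $E=2L$ in finitely many columns around $a_n$.

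Call a square *deep* if it has been vacated or its depth exceeds $E$. Suppose that a corner of $Q$ is deep. Then the whole rectangle weakly above and to the left of it is deep. It remains so during the sliding, because it receives entries only from itself.

Take two deep corners, and let $\Sigma$ be the small staircase between their rectangles. A slide starting outside $\Sigma$ never enters $\Sigma$. During a slide inside $\Sigma$, the hole receives the depth $\min(e_{\rm left},e_{\rm up}+1)$, and all upper or left neighbours outside $\Sigma$ are deep. Once both neighbours are deep, the rest of the slide moves only deep entries.

Consequently the removals from $\Sigma$ at depth at most $E$ are determined by the initial depths in $\Sigma$, truncated at $E+1$. The rule that determines them is invariant under translation along the boundary of $\delta$.

By (3.2), the truncated depths in a bounded staircase are functions of the point process in a bounded region near the wall. By Step 3, the limit process almost surely has infinitely many deep corners in both directions. The marking of our finite set of cells therefore converges in distribution, to a limit depending only on $x$. This defines $\mathbf P_x$.

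On each strip $|j|\le L$, the limit marking is a function of the limit point process, and this function commutes with shifts. So $\mathbf P_x$ is mixing under $(i,j)\mapsto(i-1,j)$, and in particular ergodic. Translation invariance and continuity in $x$ hold because the convergence is valid along every admissible sequence $(i_n,j_n)$. Reflection invariance comes from reflecting the polygon.

Finally, by (3.1) and (3.2), the cell of level $a$ with $j=n-1$ is a contact exactly when $Y_1(2a)=1$. Hence $1-c(x)=\frac4\pi\int_0^{\omega_x}\sin^2\omega\,d\omega$, as claimed. $\square$

For $0<h<\sqrt{1-x}$, put
$$V(x,h)=\frac{\pi}{2(\theta+\cot\theta)},\qquad\text{where }\cos^2\theta=\frac{x}{1-h^2},\quad 0<\theta<\frac\pi2.$$

**Theorem 4.** *One can assign to each of the $m$ trajectories $\gamma$ of $T$ a pair $(A_\gamma,\varphi_\gamma)\in[0,M]\times\mathbb R/2\mathbb Z$ so that the following hold.*

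(i) *Every star is close to a limit curve:*
$$\max_\gamma\ \sup_t\ \big|\gamma(t)-g_{A_\gamma}(t-\varphi_\gamma)\big|\longrightarrow0\quad\text{in probability.}$$

(ii) *The empirical distribution of the pairs $(A_\gamma,\varphi_\gamma)$ converges weakly, in probability, to the law of an independent pair $(A,\varphi)$. Here $\varphi$ is uniform and*
$$\mathbb P(A>a)=\frac1M\sqrt{\frac{M^2-a^2}{1-4a^2}},\qquad 0\le a\le M .$$

*Moreover:*

(iii) *Under $\mathbf P_x$ every wire has an asymptotic velocity. The velocity of a typical wire is symmetric, and its absolute value is distributed as $V(x,H)$, where $H$ has density $1/V(x,h)$ on $(0,\sqrt{1-x})$.*

*Proof.* **Step 1. Local velocities.** This step follows the approach of [7]. A marking of $\mathbb Z^2$ defines wires with positions in $\mathbb Z$: a swap $(i,j)$ exchanges positions $j-i$ and $j-i+1$ at time $i+j$. There are two translation classes of sites. The *typical wire* is the wire at the site $(0,0)$ or $(0,1)$, each chosen with probability $\frac12$. We write $\mathbf E_x$ for the resulting expectation.

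Moving one step along the wires is a bijection of the sites that commutes with translations. So the increments of the typical wire form a stationary sequence. By the ergodic theorem,
$$U_L=\frac{y(L)-y(0)}L$$
converges almost surely to a limit $U$, and the limit in negative time is the same. Let $\mu_x$ be the law of $U$. It is symmetric, by reflection invariance. We claim that for independent $U,U'$ with law $\mu_x$,
$$\mathbb E|U-U'|\le c(x). \tag{3.5}$$

The empirical law of the velocities at the sites $(0,1),\dots,(0,L)$ converges almost surely, again by the ergodic theorem. Wires keep their velocities and move by at most one position per step. So the limit is invariant under all translations, and by ergodicity it equals $\mu_x$.

Since $\mathbf E_x|U_L-U|\to0$, the pairs $(y/L,U_L)$ at the sites $(0,y)$, $0<y\le 2L$, are therefore asymptotically distributed as $\text{Lebesgue}\otimes\mu_x$. Hence the number of wires that start above the typical wire and are below it at time $L$ is
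$$L\int(U-\xi)_+\,\mu_x(d\xi)+o(L)$$
in probability. Each of them costs the typical wire an upward step, and it makes $Lc(x)/2$ such steps on average. This proves (3.5).

**Step 2. Limits of trajectories.** Let $\Lambda(\tau,y)$ be a translation invariant function of a site and the marking within a bounded distance of it. For continuous $\psi$ we have, in probability,
$$\frac1{n^2}\sum_{\tau=0}^{2n-1}\sum_{y=1}^m\psi\Big(\frac\tau n,\frac yn-\frac m{2n}\Big)\Lambda(\tau,y)\longrightarrow\int_0^2\!\!\int_{-M}^M\psi(t,z)\,\mathbf E_{x(z)}\Lambda\ dz\,dt. \tag{3.6}$$
To see this, replace $\Lambda$ by its average over a large fixed box, which changes the left side by $o(1)$. By Theorem 3 and the ergodic theorem, this average tends in mean to $\mathbf E_{x(z)}\Lambda$ when first $n$ and then the box tend to infinity. Dominated convergence gives (3.6).

There are $\binom m2$ swaps in any $n$ consecutive steps. Taking for $\Lambda$ the indicator of an upward step, we get
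$$\int_{-M}^Mc(x(z))\,dz=4M^2. \tag{3.7}$$

Let $\eta_n$ be the random measure on $\mathcal C$ that gives mass $1/n$ to each trajectory. Let $\eta$ be a subsequential limit in distribution. Almost surely, $\eta$ has mass $2M$, and for every $t$ its image under $\gamma\mapsto\gamma(t)$ is Lebesgue measure on $[-M,M]$.

Let $\nu_{t,z}$ be the conditional law of $\gamma'(t)$ given $(t,\gamma(t))=(t,z)$, under $\eta\otimes dt$. We claim that almost surely, for almost all $(t,z)$,
$$\int F\,d\nu_{t,z}\le\int F\,d\mu_{x(z)}\qquad\text{for all convex }F:\mathbb R\to\mathbb R. \tag{3.8}$$

Replace each trajectory by $\frac1L\sum_{r=0}^{L-1}\gamma(t+r/n)$. For fixed $L$ this does not change the limit $\eta$, and the derivative of the new function is the local quantity $U_L$. For continuous $\psi\ge0$, the functional
$$\gamma\mapsto\int_0^2\psi(t,\gamma(t))F(\gamma'(t))\,dt$$
is bounded and lower semicontinuous on $\mathcal C$. By (3.6), its integral against $\eta$ is at most $\iint\psi\,\mathbf E_{x(z)}F(U_L)\,dz\,dt$. Letting $L\to\infty$ and using countable dense families of $\psi$ and $F$ proves (3.8). We now fix a realisation of $\eta$ with these properties.

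**Step 3. An inequality that must be an equality.** Let $G(x,\rho)$ be the integral over $[0,\rho]$ of the decreasing rearrangement of $|U|$, where $U$ has law $\mu_x$. Equivalently,
$$G(x,\rho)=\inf_{b\ge0}\big(b\rho+\mathbf E_x(|U|-b)_+\big). \tag{3.9}$$
This is the largest flux that a fraction $\rho$ of the wires can carry. Let $R(x,h)$ be the least $\rho\in[0,1]$ with $G(x,\rho)\ge h$, and let $R(x,h)=1$ if there is none. The symmetry of $\mu_x$ and (3.5) give
$$\int_0^\infty(1-R(x,h))\,dh=\int_0^1G(x,\rho)\,d\rho=\tfrac12\mathbb E\max(|U|,|U'|)=\tfrac12\mathbb E|U-U'|\le\tfrac12c(x). \tag{3.10}$$
Put $I(h)=\int_{-M}^M\big(1-R(x(z),h)\big)dz$. By (3.7),
$$\int_0^\infty I(h)\,dh\le2M^2. \tag{3.11}$$

For the opposite bound, let $\alpha(h)$, $0<h<2M$, be the decreasing rearrangement of the amplitude under $\eta$. Attach to $\gamma$ a *rank* $h$, breaking ties at random, so that $h$ has Lebesgue distribution on $(0,2M)$ and $\gamma$ has amplitude $\alpha(h)$. Let $t$ be uniform in $[0,2]$, and let $\mathfrak p$ be the resulting joint distribution, of mass $2M$, of
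$$(z,h,s)=(\gamma(t),\,h,\,|\gamma'(t)|).$$
Its marginals in $z$ and in $h$ are Lebesgue measures.

A function in $\mathcal C$ of amplitude $A$ takes each value in $(-A,A)$ at least twice per period. So for every Borel function $f\ge0$,
$$\int f(z,h)\,s\ d\mathfrak p\ \ge\iint_{|z|<\alpha(h)}f(z,h)\,dz\,dh. \tag{3.12}$$

Fix $h_0\in(0,2M)$, and let $\rho(z,h_0)$ be the conditional probability of $\{h\le h_0\}$ given $z$. For almost all $z$ with $|z|<\alpha(h_0)$, (3.12), (3.8) and (3.9) yield
$$h_0\le\mathbb E_{\mathfrak p}\big[s\,\mathbf 1_{h\le h_0}\mid z\big]\le G\big(x(z),\rho(z,h_0)\big).$$
For almost all $z$ with $|z|>\alpha(h_0)$ we have $\rho(z,h_0)=1$, since functions of larger rank never reach $z$. In both cases $\rho(z,h_0)\ge R(x(z),h_0)$. As $\int\rho(z,h_0)\,dz=h_0$, we obtain $I(h_0)\ge2M-h_0$.

The integral of this lower bound is already $2M^2$. By (3.11) and the monotonicity of $I$, we conclude that
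$$I(h)=(2M-h)_+\qquad\text{for all }h>0, \tag{3.13}$$
$$\rho(z,h)=R(x(z),h)\qquad\text{for each }h\in(0,2M)\text{ and almost all }z. \tag{3.14}$$
Equality also holds in (3.10) at $x=x(z)$, for almost all $z$.

**Step 4. Solving for the velocities.** The function $R$ does not depend on $M$, whereas (3.13) holds for every $M\in(0,\frac12)$. This determines $R$, as follows. Put
$$\sigma(x,h)=\int_h^{\sqrt{1-x}}\frac{dh'}{V(x,h')},$$
with $\sigma(x,h)=0$ for $h\ge\sqrt{1-x}$. This function is bounded and continuous.

For $0<h<2M$, define $\alpha_0(h)\in(0,M)$ by $x(\alpha_0(h))=1-h^2$. The condition $h<\sqrt{1-x(z)}$ is equivalent to $|z|<\alpha_0(h)$, and under it $V(x(z),h)=v(z,\alpha_0(h))$. By (2.1) and Fubini's theorem,
$$\int_{-M}^M\sigma(x(z),h)\,dz=(2M-h)_+ .$$

Fix $h>0$ and put $\Delta(x)=1-R(x,h)-\sigma(x,h)$. Subtract the last identity from (3.13) and substitute $x=x(z)$. With $x_0=1-4M^2$, this gives
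$$\int_{x_0}^1\frac{\Delta(x)\,dx}{x^{3/2}\sqrt{x-x_0}}=0\qquad\text{for all }x_0\in(0,1).$$
This is Abel's equation. Multiplying by $(x_0-x_1)^{-1/2}$ and integrating over $x_0\in(x_1,1)$, we get $\int_{x_1}^1\Delta(x)x^{-3/2}dx=0$ for all $x_1\in(0,1)$. Using rational $h$ and monotonicity, we conclude that for almost all $x$,
$$R(x,h)=1-\sigma(x,h)\qquad\text{for all }h>0. \tag{3.15}$$
For such $x$, the function $G(x,\cdot)$ is the inverse $G_0(x,\cdot)$ of $1-\sigma(x,\cdot)$ on $[0,\sqrt{1-x}]$. Differentiating in $\rho$ gives (iii) for these $x$.

To pass to every $x$, define $G_L$ by (3.9) with $U_L$ in place of $U$. It is continuous in $x$, by Theorem 3. Also $G_L\ge G$, because $U$ is a conditional expectation of $U_L$. Hence $G_L\ge G_0$ for all $x$, and letting $L\to\infty$ gives $G\ge G_0$. The identity $\int_0^1G_0\,d\rho=c(x)/2$ holds almost everywhere, and thus everywhere by continuity. Now (3.10) forces $G=G_0$. This proves (iii).

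**Step 5. Identification of $\eta$.** By (3.14) and (3.15), the $(z,h)$-marginal of $\mathfrak p$ has density $1/v$ on the region $|z|<\alpha_0(h)$, where $v=v(z,\alpha_0(h))$. Given $h$, the law of $z$ has support $[-\alpha(h),\alpha(h)]$. Therefore $\alpha=\alpha_0$ almost everywhere, that is,
$$\eta(\text{amplitude}>a)=\sqrt{1-x(a)}=2\sqrt{\frac{M^2-a^2}{1-4a^2}}. \tag{3.16}$$

Put $J=\iint_{|z|<\alpha_0(h)}v\,dz\,dh$. Then
$$\int v^2\,d\mathfrak p=J,\qquad\int sv\,d\mathfrak p\ge J,\qquad\int s^2\,d\mathfrak p\le\int_{-M}^M\mathbf E_{x(z)}U^2\,dz=J.$$
The second relation is (3.12), and the third follows from (3.8) and (iii). Hence $\int(s-v)^2d\mathfrak p=0$.

So $\eta$-almost every $\gamma$, of amplitude $A$ say, satisfies $|\gamma'|=v(\gamma,A)$ almost everywhere. Then $\Phi_A\circ\gamma$ is $1$-Lipschitz. Between a minimum of $\gamma$ and the maximum one time unit later, it increases by $1$, so it is linear there. Thus $\gamma(t)=g_A(t-\varphi)$ for some $\varphi$.

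We have also shown that $\int s^2d\mathfrak p=J$. So the two laws in (3.8) have the same second moment for almost all $(t,z)$. They are then equal, as one sees by integrating (3.8) for $F(\xi)=(\xi-b)_+$ over $b\in[-1,1]$. Thus the image of $\eta$ under $\gamma\mapsto(\gamma(t),\gamma'(t))$ is the same for almost all $t$.

This map is injective on the curves $g_A(\cdot-\varphi)$, because $v(z,A)$ is strictly increasing in $A$. So $\eta$ is invariant under shifts in $t$, and the phase $\varphi$ is uniform and independent of $A$. Together with (3.16), this determines $\eta$. Hence $\eta_n\to\eta$ in probability, and the support of $\eta$ is
$$\mathcal G=\{g_A(\cdot-\varphi):0\le A\le M,\ \varphi\in\mathbb R/2\mathbb Z\}.$$

**Step 6. No wire crosses the strip too quickly.** We show that for each $\varepsilon>0$ there is $\zeta>0$ with the following property, where $b=\lceil\zeta n\rceil$. With probability tending to $1$, no wire moves from a position at most $b$ to a position at least $m-b$ within $(1-\varepsilon)n$ steps. As in the octagon bound of [3], we use the first row of the tableau.

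Such a wire would pass through swaps of levels $b,b+1,\dots,m-b-1$, in this order. Both $i$ and $j$ weakly increase along a wire. After one of $n$ rotations, the first of these swaps has $i=0$. If the last has $i=r-1$, then
$$2(r-1)+m-2b-1\le(1-\varepsilon)n.$$
For $\zeta\le\varepsilon/8$ and large $n$, this gives $r\le k+1-e$ with $e=\lceil\varepsilon n/4\rceil$.

The word $F_1\cdots F_r$ then has an increasing subsequence of length $m-2b$. By Theorem 2, the square $(1,m-2b)$ has depth at least $e$. By (3.2), $Y_e(2m-2b-1)\le2b+2e-2$. At that time, $k-e+1$ of the available heights are at least $2b+2e$, and at most $k-e$ of them are occupied.

The law of the paths is invariant under time reversal. So it suffices to show that, at time $u=2b+1$, any given height $y\ge\varepsilon n/2$ in $\mathcal Y_u$ is vacant with exponentially small probability. This probability is $\sum_{d>2k-1}f^u_d(y)^2$.

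Take $\zeta$ so small that $u\le m/2$, and write $B^\pm(y)=B_u(y\pm1,y)$. By (3.3),
$$B^+(y)^2-B^-(y)^2=\frac{y\,(m-u-1)}{\ell_{u+1}\ell_{2m-u}}.$$
So $B^+(y)-B^-(y)\ge\beta$ for $y\ge\varepsilon n/4$, where $\beta>0$ depends only on $\varepsilon$ and $\kappa$. By (3.4), we can decrease $\zeta$ so that $\lambda^u\le\beta^2/4$ for large $n$.

For $f=f^u_d$ with $d>2k-1$, extended by zero, the eigenvalue equation reads
$$\big(B^+(y)^2+B^-(y)^2-\lambda_d^u\big)f(y)=-B^+(y)B^-(y+2)f(y+2)-B^-(y)B^+(y-2)f(y-2).$$
The absolute values of the two coefficients on the right have sum at most $2$. By (3.3), this sum equals $2B^+(y)B^-(y)+o(1)$, uniformly in $y$. For $y\ge\varepsilon n/4$ and large $n$, the coefficient on the left therefore exceeds it by at least $\beta^2/2$. Hence
$$|f(y)|\le(1+\beta^2/4)^{-1}\max\big(|f(y-2)|,|f(y+2)|\big).$$
Starting from $y\ge\varepsilon n/2$, we may iterate this $\lfloor\varepsilon n/8\rfloor$ times. Since $|f|\le1$, the exponential bound follows.

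**Step 7. All wires.** We show that the largest distance of a trajectory from $\mathcal G$ tends to $0$ in probability. Suppose not. Then we can choose a deterministic sequence of $k$-triangulations with three properties: $\eta_n\to\eta$; the conclusion of Step 6 holds eventually for each rational $\varepsilon$; and some trajectories converge to a function $\gamma\in\mathcal C\setminus\mathcal G$. This function satisfies $|\gamma|\le M$ and the following two conditions.

(a) For no $g\in\mathcal G$ does $\gamma-g$ take strictly alternating signs at three times in an interval of length less than $1$. Indeed, $g$ is also a limit of trajectories, and two wires cross only once in $n$ steps.

(b) The function $\gamma$ does not pass from $-M$ to $M$ in time less than $1$.

Let $A>0$ be the amplitude of $\gamma$. Shift time so that $\gamma(\pm\frac12)=\pm A$.

Suppose first that $A<M$. Take $A'\in(A,M]$ and $t_1<t_2$. If $\Phi_{A'}(\gamma(t_2))-\Phi_{A'}(\gamma(t_1))>t_2-t_1$, choose $\varphi$ with
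$$\Phi_{A'}(\gamma(t_1))<t_1-\varphi<t_2-\varphi<\Phi_{A'}(\gamma(t_2)).$$
Then $\gamma-g_{A'}(\cdot-\varphi)$ has the signs $+,-,+$ at the times $\varphi-\frac12,t_1,t_2$, contrary to (a). Letting $A'\downarrow A$, we see that $\Phi_A(\gamma(t))-t$ is weakly decreasing.

Suppose now that $A=M$. Take $-\frac12<t_1<t_2<\frac12$. By (b), there is $A'<M$ exceeding both $|\gamma(t_1)|$ and $|\gamma(t_2)|$. If $\Phi_{A'}(\gamma(t_2))-\Phi_{A'}(\gamma(t_1))<t_2-t_1$, choose $\varphi$ with
$$-\tfrac12\le t_1-\varphi<\Phi_{A'}(\gamma(t_1)),\qquad\Phi_{A'}(\gamma(t_2))<t_2-\varphi\le\tfrac12 .$$
Then $\gamma-g_{A'}(\cdot-\varphi)$ has the signs $-,+,-$ at the times $-\frac12,t_1,t_2$, contrary to (a). Letting $A'\uparrow M$, we see that $\Phi_A(\gamma(t))-t$ is weakly increasing on $[-\frac12,\frac12]$.

In both cases $\Phi_A(\gamma(t))-t$ is monotone on $[-\frac12,\frac12]$ and vanishes at both ends. So $\gamma=g_A$, which is a contradiction.

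Assigning to each trajectory the parameters of a nearest curve in $\mathcal G$ now gives (i). The map $(A,\varphi)\mapsto g_A(\cdot-\varphi)$ is continuous on a compact space and injective for $A>0$, and $\eta$ gives no mass to $g_0$. Hence (ii) follows from Step 5. $\square$

## 4. Concluding remarks

(1) As $\kappa\to\frac12$, that is, as $M\to0$, our formulae become those for random sorting networks. By (2.1), $g_A(t)/A\to\sin\pi t$ as $A\to0$. The law of $A/M$ tends to the law with tail $\sqrt{1-r^2}$, which is the radial law of the Archimedean measure in [6]. The swap density $c(x(z))$ is asymptotic to $\frac8\pi\sqrt{M^2-z^2}$, the semicircle law of [3].

(2) By [20], $k$-triangulations are the reduced pipe dreams of $1^k\times w_0$ with $w_0\in S_m$, and the wires are the pipes that take part in crossings. Theorems 3 and 4 therefore give the density of crosses and the limit shape of these pipes in a uniformly random reduced pipe dream. The permutation carried out by the wires during the first $tn$ steps converges, after rescaling, to the permuton of $\big(g_A(-\varphi),g_A(t-\varphi)\big)$.

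(3) Between two consecutive chords of its star, a wire moves in one direction at speed $1$. The curves in $\mathcal G$ have speed bounded away from $1$. So (i) implies that the chords of each star become dense along its limit curve, and the approximation holds in the Hausdorff metric for the star itself.

(4) The proof needs $0<\kappa<\frac12$. It does not cover $k=o(n)$ or $n-2k=o(n)$, and in particular it does not contain the theorem of [6]. It also gives no rate of convergence.
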